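\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}

\newcommand\runin[1]{\vspace{6pt}\noindent\textbf{#1.}}
\newcommand\cA{\mathcal A}\newcommand\cC{\mathcal C}\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}\newcommand\cH{\mathcal H}\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}\newcommand\cP{\mathcal P}\newcommand\cR{\mathcal R}
\newcommand\cV{\mathcal V}\newcommand\EE{\mathbb E}\newcommand\RR{\mathbb R}
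\newcommand\tC{\widetilde{\mathcal C}}
\newcommand\one{\mathbf 1}
\newcommand\id{\mathrm{id}}\newcommand\ev{\mathrm{ev}}\newcommand\coev{\mathrm{coev}}
\newcommand\act{\mathrm{act}}\newcommand\fr{\mathrm{fr}}\newcommand\op{\mathrm{op}}
\newcommand\Cob{\mathbf{Cob}}\newcommand\Cell{\mathbf{Cell}}
\newcommand\LMod{\mathbf{LMod}}\newcommand\PrL{\mathbf{Pr}}
\DeclareMathOperator\Map{Map}\DeclareMathOperator\Fun{Fun}
\DeclareMathOperator\End{End}\DeclareMathOperator\Emb{Emb}
\DeclareMathOperator\Arr{Arr}\DeclareMathOperator\BDiff{BDiff}
\DeclareMathOperator\fib{fib}\DeclareMathOperator*\colim{colim}

\title{How to build a cobordism category from a Hopf pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a universal property for the $\infty$-category of $(n-1)$-connected cobordisms of dimension $2n+1$, for every $n\geq1$. Its universal cover is obtained, up to retracts, from the $\infty$-category of $n$-handlebodies and embeddings by imposing one condition: the Hopf link must be a perfect pairing. Thus a monoidal functor on handlebodies, with any idempotent complete target, extends to an anomalous field theory if and only if its Hopf pairing is nondegenerate. The extension is unique, and is defined on all families of manifolds at once. In dimensions at least five this describes the fibre of the Pontryagin--Thom map on moduli spaces of highly connected framed manifolds, in all degrees, in terms of the little discs operad.

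The proof resolves each cobordism by handlebodies and then applies a Stone--von Neumann theorem. It also gives a relative statement for manifolds of arbitrary connectivity. It uses neither Kirby calculus nor the cobordism hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article shows how to recover an odd-dimensional cobordism category, together with its diffeomorphism groups, from the pairing defined by a Hopf link. We begin with the classical picture in dimension three. The punctured torus is a Hopf algebra in the braided category of connected cobordisms \cite{CY,Kerler}. Embeddings of handlebodies span a subcategory \cite{Habiro}, on which a field theory is easy to define: any finite ribbon category will do. Kerler and Lyubashenko \cite{KL} obtain a theory on all connected cobordisms, with an anomaly, when the pairing defined by the Hopf link is nondegenerate. Kerler asked for a Hopf-algebraic presentation of the cobordism category, and for the analogous structure in higher dimensions \cite[Problem~8.16]{Ohtsuki}. The presentation was found by Bobtcheva and Piergallini \cite{BP}. These results rest on Kirby calculus, and so they concern diffeomorphism classes of $3$-manifolds.

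Johnson-Freyd and Reutter \cite{JFR} showed that the Hopf algebras themselves have no such limitation. A cancelling pair of handles, in any dimension, is a retract, and from it they build a homotopy coherent Hopf algebra. One of their motivations is to learn what these Hopf algebras know about a field theory. Our answer concerns highly connected cobordisms of odd dimension: the Hopf algebra of middle index, equipped with all operations that come from embeddings, knows everything except an invertible factor.

Fix $n\geq1$, put $d=2n+1$, and fix a tangential structure $\theta:B_\theta\to BO(d)$ with $B_\theta$ $n$-connected. Examples are orientations for $d=3$, spin structures for $d=5$, and framings for every $d$. Let $\cC$ be the $\infty$-category whose objects are the compact $(n-1)$-connected $\theta$-manifolds of dimension $2n$ bounded by a standard sphere, and in which
\[
\Map_\cC(\Sigma,\Sigma')\simeq\bigsqcup_W\BDiff^\theta_\partial(W),
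\]
with $W$ running through the $(n-1)$-connected cobordisms. Let $\cH$ be the $\infty$-category of handlebodies $\natural^g(S^n\times D^{n+1})$ with a marked disc in the boundary, and of $\theta$-embeddings fixing that disc. Both are $\EE_{2n}$-monoidal under boundary connected sum. Sending an embedding to its complement defines a monoidal functor $\partial:\cH\to\cC$. If $V\in\cH$ has genus one, the Hopf link is a morphism
\[
\omega:V\otimes V\to\one .
\]

The functor $\partial$ cannot see invertible field theories. These factor through the classifying space $|\cC|$, whereas $|\cH|$ is contractible because $\one\in\cH$ is initial. We therefore lift $\partial$ to the \emph{universal cover}
\[
\tC:=\fib(\cC\to|\cC|).
\]
It is known that $|\cC|\simeq\Omega^{\infty-1}MT\theta$ \cite{GMTW,GRW}. So $\tC$ consists of manifolds and cobordisms with a nullhomotopy of their Pontryagin--Thom invariant, and a functor out of $\tC$ is a field theory which is allowed an anomaly.

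\begin{maintheorem}[\S\ref{subsec:monoidal}]\label{thm:A}
Let $1\leq k\leq 2n$, and let $\cD$ be an idempotent complete $\EE_k$-monoidal $\infty$-category. Restriction along $\cH\to\tC$ is an equivalence
\[
\Map_{\EE_k}(\tC,\cD)\xrightarrow{\ \sim\ }\{F\in\Map_{\EE_k}(\cH,\cD): F(\omega)\text{ is a perfect pairing}\}
\]
onto a union of components of $\Map_{\EE_k}(\cH,\cD)$.
\end{maintheorem}

The condition on $F$ is a property of one morphism in the homotopy category of $\cD$. It produces, without further choices, the value of the theory on every cobordism and the coherent actions of all diffeomorphism groups. No linearity or semisimplicity is assumed. It also follows from the proof that two field theories on $\cC$ which agree on $\cH$ differ, on the component of the unit, by an invertible local system (Corollary~\ref{cor:unique}).

The category $\cH$ has more operations than the Hopf algebra axioms provide. For example, $\Map_\cH(V,\one)$ is a space of long knots. For $d\geq5$, however, embedding calculus makes all of these operations algebraic.

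\begin{maintheorem}[\S\ref{subsec:discs}]\label{thm:B}
Let $d\geq5$ and let $\theta$ be framings. Let $R$ be the universal $\EE_d$-algebra, and let $\cH_{\mathrm{alg}}$ be the full monoidal subcategory of $R$-modules generated by the higher Hochschild homology $\int_{S^n\times\RR^{n+1}}R$. The initial idempotent complete $\EE_{2n}$-monoidal $\infty$-category under $\cH_{\mathrm{alg}}$ in which the Hopf pairing is perfect is the idempotent completion of $\tC$. In particular, its space of scalars is
\[
\End(\one)\simeq\fib\Bigl(\bigsqcup_W\BDiff^\fr_\partial(W)\longrightarrow\Omega^{\infty+d}\mathbb S\Bigr),
\]
where $W$ runs through the compact $(n-1)$-connected $d$-manifolds with boundary $S^{d-1}$, and the map is the Pontryagin--Thom map.
\end{maintheorem}

The case $W=D^d$ is included, and there is no restriction to a stable range. Theorems~\ref{thm:A} and~\ref{thm:B} give an answer to Kerler's question about higher dimensions for highly connected cobordisms of odd dimension.

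\runin{Cobordisms as colimits of handlebodies}
We deduce Theorem~\ref{thm:A} from a statement about module categories, which does not require the manifolds to be highly connected. Let $\xi:B_\xi\to BO(d)$ be any tangential structure with $B_\xi$ connected, equipped with a map $\theta\to\xi$. Let $\cC_\xi$ consist of the manifolds and cobordisms whose structure map to $B_\xi$ is $n$-connected. Every connected $2n$-manifold $\Sigma$ bounded by a sphere is an object of some $\cC_\xi$, and all $h$-cobordisms out of $\Sigma$ are then morphisms. The category $\cH$ acts on $\cC_\xi$. It also acts on the category $\cH_\Sigma$ of manifolds obtained from $\Sigma\times I$ by attaching $n$-handles, and embeddings between them.

\begin{maintheorem}[Theorem~\ref{thm:descent} and Corollary~\ref{cor:modules}]\label{thm:C}
Let $\tC_\xi$ be the universal cover of $\cC_\xi$ at $\Sigma$. If $\cM$ is a presentable $\cH$-module on which $\omega$ acts as a perfect pairing, then restriction of $\cH$-linear functors is an equivalence
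\[
\Fun_\cH(\tC_\xi,\cM)\simeq\Fun_\cH(\cH_\Sigma,\cM).
\]
On presheaf categories, $\cP(\tC_\xi)\simeq\cP(\tC)\otimes_{\cP(\cH)}\cP(\cH_\Sigma)$.
\end{maintheorem}

The proof has three steps. First, a cobordism in $\cC_\xi$ has handles of index $n$ and $n+1$ only, and it becomes an $n$-handlebody when one deletes some parallel copies of each cocore of an $(n+1)$-handle. An embedded $n$-complex misses almost all such copies. It follows that $\Sigma\mapsto\Fun_\cH(\cH_\Sigma,\cM)$ is a functor on $\cC_\xi$. Second, the handle cancellation retract shows that its limit is $\Fun_\cH(\cC_\xi,\cM)$. Third, if $\omega$ is perfect then the cylinder on $\partial V$ acts as a matrix algebra, and this makes the functor locally constant. The limit of a locally constant functor over the universal cover is its value at any point. At no stage do we need to know the relations among handle decompositions.

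\runin{Related work}
For $d=3$ and an ordinary braided category $\cD$, Theorem~\ref{thm:A} is a close relative of the results of \cite{KL,BP,BBDP}, and we claim novelty there only for the proof. Juh\'asz \cite{Juhasz} presents the ordinary cobordism category in every dimension by surgeries and diffeomorphisms; the diffeomorphisms are part of his input. Negron \cite{Negron} derives the theory of a finite modular category to a functor on an $\infty$-category of marked $3$-dimensional bordisms. His bordism category differs from ours, and he does not give a universal property.

The strategy comes from skein theory. The idea that a Reshetikhin--Turaev theory is a boundary condition for an invertible skein theory is due to Walker \cite{Walker} and to Freed and Teleman; see \cite{BJSS} for the invertibility. For $d=3$, Proposition~\ref{prop:resolution} is a universal form of the gluing formulas for internal and stated skein modules \cite{GJS,CL}. Proposition~\ref{prop:heisenberg} is a universal form of Alekseev's theorem \cite{Alekseev} that the algebra of the punctured torus is a matrix algebra. Costantino and Faitg \cite{CF} compare the stated skein functor with the Kerler--Lyubashenko theory.

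Weiss and Williams \cite{WW} describe automorphisms of manifolds algebraically in the concordance stable range. Outside that range, diffeomorphism groups are related to embedding calculus by the Weiss fibre sequence \cite{Kupers}, and by the functor of Krannich and Kupers \cite{KK} from bordisms to modules over little discs. Theorem~\ref{thm:B} goes in the direction opposite to that functor.

\runin{Questions}
We leave the following open.

\begin{question}
Is there an even-dimensional version? In dimension $2n$, a handle of index $n$ need not be attached trivially from either side, so Proposition~\ref{prop:generators} has no direct analogue.
\end{question}

\begin{question}
Is $|\cC_\xi|$ a union of components of $\Omega^{\infty-1}MT\xi$ for every $\xi$?
\end{question}

\begin{question}
Can $\cH$ be described in terms of the lax smash products of \cite{JFR}? This would give a counterpart of Theorem~\ref{thm:B} for $d=3$.
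\end{question}

\section{Handlebodies and the Hopf pairing}\label{sec:geometry}

This section contains all of the geometry. After fixing conventions, we find generators for $\cC_\xi$ in \S\ref{subsec:generators}, resolve cobordisms by handlebodies in \S\ref{subsec:resolution}, and identify the cylinder on $\partial V$ in \S\ref{subsec:pairing}.

\subsection{Preliminaries}\label{subsec:prelim}

From now on ``category'' means $\infty$-category, and we use the language of \cite{HTT,HA}. A pairing $X\otimes Y\to\one$ is \emph{perfect} if it is the counit of a duality, whose unit is then a morphism $\one\to Y\otimes X$. A map of spaces is \emph{$m$-connected} if it is bijective on $\pi_i$ for $i<m$ and surjective on $\pi_m$.

In this subsection $\cH$ is any small monoidal category. An \emph{$\cH$-module} is a category with a left action, and $\Fun_\cH$ denotes the category of strongly linear functors. A \emph{presentable} module is a presentable category on which each object of $\cH$ acts cocontinuously. Equivalently, it is a module in $\PrL$ over the presheaf category $\cP(\cH)$ with Day convolution \cite[\S4.8.1]{HA}. If $\cA$ is a small module and $\cM$ a presentable one, then linear functors $\cA\to\cM$ are the same as cocontinuous linear functors $\cP(\cA)\to\cM$, and their colimits are computed pointwise. A right adjoint of a linear functor is lax linear. When it is strongly linear, the adjunction is an adjunction of modules \cite[\S7.3.2]{HA}.

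\begin{lemma}\label{lem:coslices}
Suppose that the unit of $\cH$ is initial, and let $\cE$ be a small $\cH$-module. Then $x\mapsto\cE_{x/}$ is a diagram of $\cH$-modules indexed by $\cE^\op$, with colimit $\cE$.
\end{lemma}
\begin{proof}
Since $\one$ is initial, $\cH$ is the fibre over $\one$ of the monoidal source functor $\Arr(\cH)\to\cH$. It therefore acts on $\Arr(\cE)$ over the source functor to $\cE$, by $X\otimes(x\to y)=(x\to X\otimes y)$. The source functor is a cartesian fibration with fibres $\cE_{x/}$. Its cartesian morphisms are those inverted by the target functor, so the action preserves them, and straightening gives the diagram of modules.

Colimits of modules are computed on underlying categories. Hence the colimit is the localization of $\Arr(\cE)$ at the cartesian morphisms \cite[Cor.~3.3.4.3]{HTT}. The target functor is linear, and it is this localization because it has the fully faithful right adjoint $y\mapsto\id_y$.
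\end{proof}

\begin{construction}\label{cons:central}
Suppose that $\cH$ is $\EE_2$-monoidal, with braiding $c$. Then $\cH$-modules form a monoidal $(\infty,2)$-category, and $\cH$ is the endomorphism category of its unit. Concretely, $X\otimes-$ is a linear endofunctor of every module, monoidally in $X$, and it commutes with all linear functors. Thus $\Fun_\cH(\cA,\cM)$ has a left action by postcomposition and a right action by precomposition,
\[
Z\cdot X:=Z\circ(X\otimes-).
\]
The two actions agree under the equivalence, given by the braiding, between $\cH$ and its monoidal reverse. In particular, a pairing $e:X\otimes Y\to\one$ acts on the right as $e\circ c^{\pm1}:Y\otimes X\to\one$ acts on the left. The sign depends on conventions and will not matter.
\end{construction}

\subsection{Cobordism categories}\label{subsec:cob}

A \emph{tangential structure} is a map $\xi:B_\xi\to BO(d)$ of pointed connected spaces. Framed manifolds thus inherit $\xi$-structures. An object of $\Cob_\xi$ is a compact smooth $2n$-manifold $\Sigma$, with a $\xi$-structure on $\RR\oplus T\Sigma$, which agrees near its boundary with the cube $I^{2n}$. Mapping spaces are the moduli spaces of $\xi$-cobordisms that are standard products along the boundary. This is the version with fixed boundary of the category of \cite{GMTW}. It is also $\Omega^{2n}$, taken at a point, of the extended bordism category \cite{CS}. We write $\partial W$ for the \emph{outgoing} end of a cobordism $W$. We use three standard facts.
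\begin{enumerate}
\item[(C1)] Inserting manifolds into little cubes makes $\Cob_\xi$ an $\EE_{2n}$-monoidal category, naturally in $\xi$. The tensor product is boundary connected sum, and $\one=I^{2n}$.
\item[(C2)] Each object $\Sigma$ has a dual $\Sigma^\vee$, its mirror image. The cobordisms $\ev:\Sigma\otimes\Sigma^\vee\to\one$ and $\coev:\one\to\Sigma^\vee\otimes\Sigma$ are both $\Sigma\times I$. The transpose $W^t$ of a cobordism is $W$ read backwards.
\item[(C3)] By isotopy extension, taking complements identifies $(\Cob_\xi)_{\Sigma/}$ with the category of cobordisms out of $\Sigma$ and $\xi$-embeddings relative to $\Sigma$. Here outgoing ends are removed and side boundaries are preserved. The identification respects $\otimes$ and gluing along $\Sigma$.
\end{enumerate}

\begin{definition}
Let $\cC_\xi\subset\Cob_\xi$ consist of the objects and cobordisms whose map to $B_\xi$ is $n$-connected, and write $\cN_\Sigma:=(\cC_\xi)_{\Sigma/}$. A \emph{handlebody of genus $g$ on $\Sigma$} is a $\xi$-cobordism obtained from $\Sigma\times I$ by attaching $g$ handles of index $n$.
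\end{definition}

\begin{lemma}\label{lem:connectivity}
A cobordism between objects of $\cC_\xi$ lies in $\cC_\xi$ if and only if it is $(n-1)$-connected relative to one, equivalently each, of its ends. In particular $\cC_\xi$ is a subcategory. Every handlebody $C$ on $\Sigma\in\cC_\xi$ lies in $\cN_\Sigma$, and for $W\in\cN_\Sigma$ we have $\Map_{\cN_\Sigma}(C,W)\simeq\Emb^\xi_\Sigma(C,W)$.
\end{lemma}
\begin{proof}
If a composite $\Sigma\to W\to B_\xi$ is $n$-connected, then the second map is $n$-connected exactly when the first is $(n-1)$-connected. This proves the first claim, and shows that $C\to B_\xi$ is $n$-connected. Read backwards, $C$ has handles of index $n+1$ only. So $\partial C\to C$ is $n$-connected, and so is the inclusion into $W$ of the complement of any embedded copy of $C$. Now apply (C3).
\end{proof}

Let $\cH_\Sigma\subset\cN_\Sigma$ be the full subcategory of handlebodies. For the rest of the article, fix a map $\theta\to\xi$ with $B_\theta$ $n$-connected. Put $\cC:=\cC_\theta$, and let $\cH:=\cH_\one\subset\cC_{\one/}$. These are the $\EE_{2n}$-monoidal categories of the introduction. By Lemma~\ref{lem:connectivity}, $\cC$ acts on $\cC_\xi$, and so does $\cH$ through $\partial$. By Lemma~\ref{lem:coslices}, $\cH$ acts on each $\cN_\Sigma$. This action is boundary connected sum, and it preserves $\cH_\Sigma$.

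\begin{definition}
The \emph{universal cover} of $\cC_\xi$ at $\Sigma$ is $\tC_\xi:=\cC_\xi\times_{|\cC_\xi|}|\cN_\Sigma|$. We write $\tC$ when $\xi=\theta$ and $\Sigma=\one$.
\end{definition}

Since $|\cN_\Sigma|$ is contractible, $\tC_\xi$ is the fibre of $\cC_\xi\to|\cC_\xi|$, and $|\tC_\xi|$ is contractible. The definition shows that $\tC$ is $\EE_{2n}$-monoidal under $\cH$, that it acts on $\tC_\xi$, and that $\cN_\Sigma\to\tC_\xi$ is $\cH$-linear. The projection $\tC_\xi\to\cC_\xi$ is pulled back from a map of spaces, so it is both a left and a right fibration. In particular it is conservative and induces equivalences on coslices.

\begin{remark}\label{rem:GRW}
By \cite{GMTW} and the theorems on surgery below the middle dimension in \cite[\S\S2--4]{GRW}, the Pontryagin--Thom construction gives $|\cC|\simeq\Omega^{\infty-1}MT\theta$. See \cite[\S3]{HP} for an account in odd dimensions. We use this only for the formula for $\End(\one)$ in Theorem~\ref{thm:B}.
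\end{remark}

\subsection{Generators}\label{subsec:generators}

Stand an $(n+1)$-dimensional half-disc on the incoming face of the identity cobordism $I^{2n}\times I$. Let $V$ be a regular neighbourhood of the union of the incoming face and the curved face of the half-disc. This is a handlebody of genus one, and $h:=\partial V$ is a punctured $S^n\times S^n$. The complement of $V$ has a single handle, of index $n+1$. We obtain a retract
\[
\one\xrightarrow{\ \eta\ }V\xrightarrow{\ \epsilon\ }\one,\qquad\epsilon\eta\simeq\id,
\]
in $\cH$. We use the same letters for its image $\one\to h\to\one$ in $\cC$.

\begin{lemma}\label{lem:standard}
Every handlebody of genus $g$ on $\Sigma\in\cC_\xi$ is equivalent in $\cN_\Sigma$ to $V^{\otimes g}\otimes\id_\Sigma$.
\end{lemma}
\begin{proof}
By induction and Lemma~\ref{lem:connectivity} we may take $g=1$. The core of the handle gives a nullhomotopy in $B_\xi$ of the attaching sphere $S^{n-1}\subset\Sigma$. As $\Sigma\to B_\xi$ is $n$-connected, this lifts to a nullhomotopy in $\Sigma$. Since $2(n-1)+1<2n$, a generic homotopy of $(n-1)$-spheres in $\Sigma$ is an isotopy. We can therefore move the attaching sphere along the lifted nullhomotopy to a small standard sphere near the boundary of $\Sigma$.

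The handlebody is now $E\natural(\Sigma\times I)$, where $E$ is a $D^{n+1}$-bundle over $S^n$ whose map to $B_\xi$ is nullhomotopic. The bundle is then stably trivial and of rank $n+1$, hence trivial. Identify $E$ with the standard $S^n\times D^{n+1}\subset\RR^d$. Relative to the standard framing, its $\xi$-structure is an element of $\pi_n\fib(\xi)$. This element vanishes in $\pi_nB_\xi$, so it comes from $\pi_nO(d)$. The map $\pi_nO(n+1)\to\pi_nO(d)$ is surjective, so we can change the trivialization of $E$ to make the $\xi$-structure standard.
\end{proof}

\begin{prop}\label{prop:generators}
Let $\cE$ be $\cC_\xi$ or $\tC_\xi$. Every morphism of $\cE$ is a composite of equivalences and of morphisms $\eta\otimes x:x\to V\otimes x$ and $\epsilon\otimes x:V\otimes x\to x$.
\end{prop}
\begin{proof}
A morphism $W$ of $\cC_\xi$ is $(n-1)$-connected relative to both ends. We claim that it has a decomposition with handles of index $n$ and $n+1$ only. For $n=1$, cancel the handles of index $0$ and $3$. For $n\geq2$ we use handle trading \cite{Wall}: if a $d$-dimensional cobordism is $r$-connected relative to its incoming end and $r\leq d-4$, then its handles of index $i\leq r$ can be eliminated in turn, at the cost of new handles of index $i+2$. We apply this with $r=n-1$ from each end. Neither application creates handles of an index that the other removes.

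By Lemma~\ref{lem:connectivity}, applied from either end, all intermediate levels lie in $\cC_\xi$. By Lemma~\ref{lem:standard}, an $n$-handle on $\Sigma$ is $\eta\otimes\Sigma$ up to an equivalence. A cobordism to $\Sigma$ with a single $(n+1)$-handle, read backwards, has a single $n$-handle, and the same holds for $\epsilon\otimes\Sigma$. The proof of Lemma~\ref{lem:standard} does not depend on the direction of time, so these two agree up to an equivalence of their sources.

Finally, factorizations lift along the left and right fibration $\tC_\xi\to\cC_\xi$. The lift of $\eta\otimes\Sigma$ with source $x$ is $\eta\otimes x$, and the lift of $\epsilon\otimes\Sigma$ with target $x$ is $\epsilon\otimes x$.
\end{proof}

\subsection{Resolving a cobordism by handlebodies}\label{subsec:resolution}

The next result is the only one about families of embeddings that we need for Theorems~\ref{thm:A} and~\ref{thm:C}.

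\begin{prop}\label{prop:resolution}
For every $W\in\cN_\Sigma$ there are a poset $J$ and a diagram $(W_j\to W)_{j\in J}$, with $W_j\in\cH_\Sigma$, having the following property. For all $U:\Sigma_0\to\Sigma$ in $\cC_\xi$, all $X\in\cH$ and all $C\in\cH_{\Sigma_0}$, the map
\[
\colim_{j\in J}\Map_{\cN_{\Sigma_0}}\bigl(C,X\otimes(W_j\circ U)\bigr)\longrightarrow\Map_{\cN_{\Sigma_0}}\bigl(C,X\otimes(W\circ U)\bigr)
\]
is an equivalence.
\end{prop}
\begin{proof}
Write $W$ as a handlebody with disjoint $(n+1)$-handles $D^{n+1}\times D^n$ attached along $S^n\times D^n$. An element $j\in J$ assigns to each of these handles a nonempty finite set of pairwise disjoint closed round discs $\delta$ in the interior of $D^{n+1}$. We order $J$ by reverse inclusion of these finite sets. Let $W_j\subset W$ be the complement of the tubes $\delta\times D^n$. A disc $D^{n+1}$ with $m\geq1$ holes is obtained from a collar of its outer boundary by attaching $m-1$ handles of index $n$. Hence $W_j$ is a handlebody on $\Sigma$.

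Put $N=X\otimes(W\circ U)$ and $N_j=X\otimes(W_j\circ U)$, so that $N_j$ is the complement in $N$ of the same tubes. Let $K\subset C$ be the union of $\Sigma_0$ and the cores of the handles, extended through the collar. Let $O_j\subset\Emb^\xi_{\Sigma_0}(C,N)$ be the open set of embeddings $e$ with $e(K)\subset N_j$. Shrinking $C$ towards $K$ shows that $\Emb^\xi_{\Sigma_0}(C,N_j)\to O_j$ is a weak equivalence. By the Seifert--van Kampen theorem \cite[Thm.~A.3.1]{HA}, the $O_j$ have homotopy colimit $\Emb^\xi_{\Sigma_0}(C,N)$ provided that, for each $e$, the poset $J_e=\{j:e\in O_j\}$ is weakly contractible.

Fix $e$ and an $(n+1)$-handle. The part of $e(K)$ in this handle lies in finitely many smooth $n$-discs. Its projection to $D^{n+1}$ is therefore compact and of measure zero. Let $G$ be the complement of the projection in the interior of $D^{n+1}$; it is open and nonempty. Consider the simplicial complex whose vertices are the closed round discs in $G$ and whose simplices are the pairwise disjoint families. Finitely many such discs cannot cover $G$, since $G$ is not compact, so some further disc is disjoint from all of them. Every finite subcomplex thus lies in a cone, and the complex is contractible. The poset $J_e$ is the opposite of the product of the face posets of these complexes, so it is weakly contractible.
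\end{proof}

\subsection{The Hopf pairing and the cylinder}\label{subsec:pairing}

The transpose $V':=(\epsilon^t:\one\to h^\vee)$ is a handlebody of genus one, so $V'\simeq V$. Since $\ev\circ(\eta\otimes\epsilon^t)\simeq\epsilon\eta\simeq\id$, evaluation is a morphism of $\cH$,
\[
\omega:V\otimes V'\to\one .
\]
It embeds the two cores as a Hopf link, and we call it the \emph{Hopf pairing}.

The manifold $h$ is a disc with two $n$-handles, whose cores are the spheres $a=S^n\times*$ and $b=*\times S^n$. Hence the cylinder $A:=(\coev:\one\to h^\vee\otimes h)$ is a handlebody of genus two. By a triangle identity, $\ev\otimes h$ is a morphism of $\cH$,
\[
\act:V\otimes A\to V .
\]

We will compare several pairings with $\omega$. A morphism $X\to\one$ of $\cH$ is an embedding of $X$ into the cube. Call it \emph{unknotted} if its complement contains disjoint $(n+1)$-discs $\Delta_1,\dots,\Delta_g$ with boundary on $\partial X$, where $g$ is the genus of $X$, such that $\partial\Delta_i$ meets the belt sphere of the $i$th handle transversely in one point and misses the other belt spheres.

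\begin{lemma}\label{lem:unknotted}
Let $e:X\otimes Y\to\one$ be a pairing in $\cH$ such that $\partial e$ is perfect in $\cC$. Suppose that one of the restrictions $X\to\one$ and $Y\to\one$ of $e$ is unknotted. Then $e$ is equivalent to the pairing $\omega^{(g)}:V^{\otimes g}\otimes V'^{\otimes g}\to\one$ formed from $g$ nested copies of $\omega$, for some $g$.
\end{lemma}
\begin{proof}
We first check that an unknotted $X\to\one$ is determined, as an object of $\cH_{/\one}$, by its genus. As in the proof of the handle cancellation theorem, an isotopy arranges that $\partial\Delta_i$ runs over the $i$th handle along a parallel copy of its core, and otherwise stays on the collar of the incoming face. Then $X$ is a regular neighbourhood of the union of this collar with the curved faces of $g$ disjoint half-discs standing on it. By the disc theorem, any two such families of half-discs are ambient isotopic. The $\theta$-structures are inherited from the cube, so the isotopy is an equivalence over $\one$.

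Next, a pairing $e$ with $\partial e$ perfect is determined by its restriction $X\to\one$. Indeed, by uniqueness of duals, $\partial Y$ is the dual of $\partial X$ and $\partial e$ is the evaluation. The cobordism $Y:\one\to\partial Y$ is then the transpose of the complement $p:\partial X\to\one$ of $X$. A homotopy $\partial e\circ(X\otimes Y)\simeq\id$ is the same as a homotopy $p\circ X\simeq\id$. In the same way, $e$ is determined by $Y\to\one$.

Finally, both restrictions of $\omega^{(g)}$ are unknotted. The discs are the cores of the handles of the complements $\epsilon^{\otimes g}$ and $(\eta^t)^{\otimes g}$.
\end{proof}

\begin{prop}\label{prop:heisenberg}
Let $F$ be a monoidal functor out of $\cH$ such that $F(\omega)$ is perfect.
\begin{enumerate}
\item The pairings $F(\omega\circ c^{\pm1}):FV'\otimes FV\to\one$ are perfect.
\item The mate $\mu:FA\to FV'\otimes FV\otimes FA\to FV'\otimes FV$ of $F(\act)$ is an equivalence.
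\end{enumerate}
\end{prop}
\begin{proof}
In a braided category, a perfect pairing composed with a braiding is perfect. The restriction of $\omega\circ c^{\pm1}$ to $V$ is $\epsilon$. So (1) follows from Lemma~\ref{lem:unknotted}.

For (2), consider the pairing
\[
\pi:(V'\otimes V)\otimes A\xrightarrow{\ V'\otimes\act\ }V'\otimes V\xrightarrow{\ \omega\circ c\ }\one .
\]
Its image in $\cC$ consists of two nested perfect pairings, and so is perfect. Its restriction $A\to\one$ has complement $\eta^t\otimes\epsilon$. In other words, the cube is assembled from $A=h\times[0,1]$ by gluing $V$ to $h\times0$ and the complement of $V$ to $h\times1$. The sphere $b\times0$ bounds a disc in $V$, and $a\times1$ bounds a disc in the complement of $V$. These discs are disjoint. The handles of $A$ are the products with $[0,1]$ of the handles of $h$. Thus each of the two spheres meets the belt sphere of its own handle once and misses the other. So $A\to\one$ is unknotted, and $F(\pi)$ is perfect by Lemma~\ref{lem:unknotted}.

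By a triangle identity, $F(\pi)$ is the composite of $\id\otimes\mu$ with the nested pairing $(FV'\otimes FV)\otimes(FV'\otimes FV)\to\one$ formed from $F(\omega)$ and $F(\omega\circ c)$. This nested pairing is perfect as well. So $\mu$ is the comparison between two duals of the same object.
\end{proof}

\begin{remark}
The manifold $h$ underlies the Hopf algebra that \cite{JFR} attach to a cancelling pair of handles of indices $n-1$ and $n$ in dimension $2n-1$. Our proofs do not use that structure, but Proposition~\ref{prop:heisenberg} plays the role of the Hopf axiom. Its classical counterpart says that the Heisenberg double of a finite-dimensional Hopf algebra is a matrix algebra, which is a reformulation of the invertibility of a shear map.
\end{remark}

\section{The Main Construction}\label{sec:main}

We now prove Theorems~\ref{thm:A} and~\ref{thm:C}. In \S\ref{subsec:cellular} we make $\Sigma\mapsto\Fun_\cH(\cH_\Sigma,\cM)$ functorial in cobordisms. In \S\ref{subsec:SvN} we show that this functor is locally constant when $\omega$ is perfect, and in \S\ref{subsec:descent} we compute its limit. We pass from modules to monoidal categories in \S\ref{subsec:monoidal}. Throughout, $\cM$ is a presentable $\cH$-module.

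\subsection{Cellular functors}\label{subsec:cellular}

A cobordism $U:\Sigma_0\to\Sigma$ induces
\[
U_*:\Fun_\cH(\cN_{\Sigma_0},\cM)\to\Fun_\cH(\cN_\Sigma,\cM),\qquad (U_*Z)(W)=Z(W\circ U).
\]
By Lemma~\ref{lem:coslices}, these assemble into a functor on $\cC_\xi$.

\begin{definition}
A linear functor $\cN_\Sigma\to\cM$ is \emph{cellular} if its underlying functor is left Kan extended from $\cH_\Sigma$. We write $\Cell(\Sigma)\subset\Fun_\cH(\cN_\Sigma,\cM)$ for the full subcategory of cellular functors.
\end{definition}

\begin{prop}\label{prop:cellular}\mbox{}
\begin{enumerate}
\item Restriction is an equivalence $\Cell(\Sigma)\simeq\Fun_\cH(\cH_\Sigma,\cM)$.
\item Every linear $Z:\cN_\Sigma\to\cM$ receives a universal map $Z^{\mathrm{cell}}\to Z$ from a cellular functor, and this map is an equivalence on $\cH_\Sigma$.
\item Each $U_*$ preserves cellular functors. Hence $\Cell$ is a functor on $\cC_\xi$.
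\end{enumerate}
\end{prop}
\begin{proof}
The inclusion $i:\cH_\Sigma\to\cN_\Sigma$ induces an adjunction $i_!:\cP(\cH_\Sigma)\rightleftarrows\cP(\cN_\Sigma):i^*$. Here $i_!$ is linear and fully faithful, and $i^*$ is cocontinuous and lax linear. Proposition~\ref{prop:resolution} with $U=\id$, applied first to $\one$ and then to $X$, gives
\[
X\otimes i^*W\simeq\colim_j X\otimes W_j\simeq i^*(X\otimes W)
\]
for all $X\in\cH$ and $W\in\cN_\Sigma$. So $i^*$ is strongly linear. Precomposition with $i^*$ is therefore a fully faithful left adjoint to restriction $\Fun_\cH(\cN_\Sigma,\cM)\to\Fun_\cH(\cH_\Sigma,\cM)$. On underlying functors it is left Kan extension. This proves (1) and (2).

Since $i_!i^*W\simeq\colim_jW_j$, a functor $Z$ is cellular if and only if $\colim_jZ(W_j)\to Z(W)$ is an equivalence for all $W$. In that case its cocontinuous extension factors through $i^*$.

Now let $Z$ be cellular on $\cN_{\Sigma_0}$. By Proposition~\ref{prop:resolution} with $X=\one$, the map of presheaves $\colim_j(W_j\circ U)\to W\circ U$ is an equivalence after restriction to $\cH_{\Sigma_0}$. So $Z$ inverts it, which says that $U_*Z$ is cellular.
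\end{proof}

\subsection{A Stone--von Neumann theorem}\label{subsec:SvN}

\begin{definition}
The module $\cM$ is \emph{nondegenerate} if the action $\cH\to\End(\cM)$ sends $\omega$ to a perfect pairing.
\end{definition}

\begin{prop}\label{prop:SvN}
If $\cM$ is nondegenerate, then $\Cell$ sends every morphism of $\cC_\xi$ to an equivalence.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:generators} and the relation $\epsilon\eta\simeq\id$, it is enough to treat $\eta\otimes\Sigma$. The functor $s=-\circ(\eta\otimes\Sigma):\cN_{h\otimes\Sigma}\to\cN_\Sigma$ preserves handlebodies. By Proposition~\ref{prop:cellular}(1), we must show that
\[
s^*:\cR:=\Fun_\cH(\cH_\Sigma,\cM)\longrightarrow\cR':=\Fun_\cH(\cH_{h\otimes\Sigma},\cM)
\]
is an equivalence. We will show that both sides are monadic over $\cR$, with the same monad.

Construction~\ref{cons:central}, applied to the action of $\cC$, makes $h\otimes-\dashv h^\vee\otimes-$ an adjunction of linear endofunctors of $\cC_\xi$. On coslices it induces an $\cH$-linear adjunction
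\[
T:\cN_\Sigma\rightleftarrows\cN_{h\otimes\Sigma}:T^R,\qquad TW=\id_h\otimes W,\quad T^RW'=(\id_{h^\vee}\otimes W')\circ(\coev\otimes\Sigma).
\]
From these formulas,
\[
T^RT\simeq A\otimes-,\qquad sT\simeq V\otimes-,
\]
and the map $sTT^RT\to sT$ induced by the counit is $\act\otimes-$. The functor $T$ is linear and sends $\id_\Sigma$ to $\id_{h\otimes\Sigma}$. By Lemma~\ref{lem:standard}, it restricts to an essentially surjective functor $\cH_\Sigma\to\cH_{h\otimes\Sigma}$. As $T^RT$ preserves handlebodies, so does $T^R$. Hence $T^*:\cR'\to\cR$ is conservative and cocontinuous, and has left adjoint $(T^R)^*$. Its monad is $Z\mapsto Z\cdot A$.

The composite $T^*s^*:\cR\to\cR$ is $Z\mapsto Z\cdot V$. It is cocontinuous, and it is conservative because $\one$ is a retract of $V$. By Proposition~\ref{prop:heisenberg}(1), $\omega\circ c^{\pm1}$ acts on $\cM$ as the counit of an adjunction. Both functors and the counit are linear, so this is an adjunction of modules, and it induces an adjunction on $\cR$ by postcomposition. By Construction~\ref{cons:central}, $\omega$ is therefore perfect for the right action on $\cR$. So $T^*s^*$ has left adjoint $Z\mapsto Z\cdot V'$, and its monad is $Z\mapsto Z\cdot V'\cdot V$.

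By the Barr--Beck theorem, both $T^*$ and $T^*s^*$ are monadic. The functor $s^*$ is an equivalence as soon as the map of monads that it induces is one \cite[Cor.~4.7.3.16]{HA}. That map is the unit of the second adjunction followed by the counit of the first:
\[
Z\cdot A\longrightarrow Z\cdot V'\cdot V\cdot A\xrightarrow{\ \act\ }Z\cdot V'\cdot V .
\]
This is the map $\mu$ for the right action of $\cH$ on $\cR$. It is an equivalence by Proposition~\ref{prop:heisenberg}(2).
\end{proof}

\subsection{Field theories as global sections}\label{subsec:descent}

For an object $x$ of $\tC_\xi$ lying over $\Sigma'$, we write $\cN_x$ and $\Cell(x)$ for $\cN_{\Sigma'}$ and $\Cell(\Sigma')$.

\begin{theorem}\label{thm:descent}
Let $\cE$ be $\cC_\xi$, or its universal cover $\tC_\xi$ at $\Sigma$. Then
\[
\Fun_\cH(\cE,\cM)\simeq\lim_{x\in\cE}\Cell(x).
\]
If $\cM$ is nondegenerate, then restriction $\Fun_\cH(\tC_\xi,\cM)\to\Fun_\cH(\cH_\Sigma,\cM)$ is an equivalence.
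\end{theorem}
\begin{proof}
We have $\cE_{x/}\simeq\cN_x$, so Lemma~\ref{lem:coslices} gives $\Fun_\cH(\cE,\cM)\simeq\lim_x\Fun_\cH(\cN_x,\cM)$. By Proposition~\ref{prop:cellular}(3), the categories $\Cell(x)$ form a full subdiagram. For the first claim we must show that, for every linear $Z:\cE\to\cM$, all of its restrictions $Z_x:\cN_x\to\cM$ are cellular.

Let $U:x\to y$ be a morphism of $\cE$. The map $U_*(Z_x^{\mathrm{cell}})\to U_*Z_x\simeq Z_y$ has cellular source, so it factors uniquely through a map
\[
\kappa_U:U_*(Z_x^{\mathrm{cell}})\to Z_y^{\mathrm{cell}}.
\]
By uniqueness, $\kappa_{U'U}\simeq\kappa_{U'}\circ U'_*\kappa_U$, and $\kappa_U$ is an equivalence if $U$ is. If $U=\eta\otimes x$, then $-\circ U$ preserves handlebodies. So $\kappa_U$ is an equivalence on handlebodies, and hence an equivalence. Since $(\epsilon\otimes x)(\eta\otimes x)\simeq\id$, the map $\kappa_{\epsilon\otimes x}$ is an equivalence too. By Proposition~\ref{prop:generators}, every $\kappa_U$ is an equivalence. The value of $\kappa_U$ at the handlebody $\id_y$ is the canonical map
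\[
Z_x^{\mathrm{cell}}(U)\longrightarrow Z(y)=Z_x(U).
\]
As $U$ is an arbitrary object of $\cN_x$, the functor $Z_x$ is cellular.

If $\cM$ is nondegenerate, then by Proposition~\ref{prop:SvN} the diagram $\Cell$ on $\tC_\xi$ factors through the contractible space $|\tC_\xi|$. So the projection from its limit to its value $\Cell(\Sigma)\simeq\Fun_\cH(\cH_\Sigma,\cM)$ at the base point is an equivalence.
\end{proof}

\begin{corollary}\label{cor:modules}
Restriction of modules along $\cP(\cH)\to\cP(\tC)$ is fully faithful, and its image consists of the nondegenerate modules. Moreover, $\cP(\tC)\otimes_{\cP(\cH)}\cP(\cH_\Sigma)\simeq\cP(\tC_\xi)$.
\end{corollary}
\begin{proof}
An object of a limit of monoidal categories is dualizable if its images are \cite[Prop.~4.6.1.11]{HA}. So $V$ is dualizable in $\tC$. Since $\tC\to\cC$ is conservative and $\partial\omega=\ev$, the pairing $\omega$ is perfect in $\tC$. Hence every $\cP(\tC)$-module restricts to a nondegenerate module.

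Restriction has the right adjoint $\Fun_\cH(\tC,-)$, with counit given by evaluation at $\one$. Take $\xi=\theta$ and $\Sigma=\one$ in Theorem~\ref{thm:descent}. It says that the counit is an equivalence on nondegenerate modules, so all of these are in the image. By a triangle identity and the conservativity of restriction, the unit is always an equivalence. So restriction is fully faithful.

Finally, the natural map $\cP(\tC)\otimes_{\cP(\cH)}\cP(\cH_\Sigma)\to\cP(\tC_\xi)$ is a map of nondegenerate modules. By Theorem~\ref{thm:descent} it induces an equivalence on maps into any nondegenerate module.
\end{proof}

This proves Theorem~\ref{thm:C}.

\subsection{The monoidal universal property}\label{subsec:monoidal}

It remains to apply a standard fact about homological epimorphisms. We include a proof.

\begin{lemma}\label{lem:epi}
Let $k\geq1$, and let $f:P\to Q$ be a map of $\EE_k$-algebras in $\PrL$ such that $\LMod_Q\to\LMod_P$ is fully faithful. For every $\EE_k$-algebra $D$, the map $\Map_{\EE_k}(Q,D)\to\Map_{\EE_k}(P,D)$ is the inclusion of those components on which the left $P$-module $D$ is restricted from $Q$.
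\end{lemma}
\begin{proof}
The hypothesis is equivalent to $Q\otimes_PQ\simeq Q$. Let $k=1$. Since $D$ is the endomorphism algebra of the right $D$-module $D$, a map $Q\to D$ is the same as an extension of this module to a $Q$-$D$-bimodule \cite[\S4.7.1]{HA}. The same holds for $P$. By hypothesis, $Q$-$D$-bimodules form the full subcategory of those $P$-$D$-bimodules $N$ for which $N\to Q\otimes_PN$ is an equivalence. This proves the case $k=1$.

The hypothesis passes to each tensor power $f^{\otimes m}$, so these are all epimorphisms of $\EE_1$-algebras. For $k>1$, view $\EE_k$-algebras as $\EE_{k-1}$-algebras in $\EE_1$-algebras \cite[Thm.~5.1.2.2]{HA}. Then $\Map_{\EE_k}(Q,D)$ is a space of natural transformations. As such it is a limit, over the twisted arrow category of $\EE_{k-1}^\otimes$, of products of the spaces $\Map_{\EE_1}(Q^{\otimes m},D)$. The same holds for $P$. So our map is a limit of inclusions of components, and is itself such an inclusion. A point $P\to D$ is in its image if and only if all of the associated $\EE_1$-maps $P^{\otimes m}\to D^{\otimes m}\to D$ factor through $Q^{\otimes m}$. This happens exactly when the $\EE_1$-map $P\to D$ factors through $Q$.
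\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
After enlarging the universe we may assume that $\cD$ is small. By Corollary~\ref{cor:modules} and Lemma~\ref{lem:epi}, the map
\[
\Map_{\EE_k}(\tC,\cP(\cD))\to\Map_{\EE_k}(\cH,\cP(\cD))
\]
is the inclusion of the components of those $F$ for which $\cP(\cD)$ is a nondegenerate module. This holds if $F(\omega)$ is perfect. Conversely, $F(\omega)$ is perfect if $F$ extends, since $\omega$ is perfect in $\tC$.

We must still check that the extension lands in $\cD$ when $F$ does. Consider the objects of $\tC$ that are retracts of objects in the image of $\cH$. The unit is one. Since $x$ is a retract of $V\otimes x$, the object $x$ is one if and only if $V\otimes x$ is. As $\tC$ is connected, Proposition~\ref{prop:generators} shows that every object is such a retract. Since $\cD$ is idempotent complete, it is closed under retracts in $\cP(\cD)$.
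\end{proof}

\section{Special cases and consequences}

We finish with two applications. In \S\ref{subsec:unique} we return from $\tC$ to $\cC$, and in \S\ref{subsec:discs} we build field theories from $\EE_d$-algebras and prove Theorem~\ref{thm:B}.

\subsection{What the handlebodies know}\label{subsec:unique}

Let $\cC_0\subset\cC$ be the connected component of the unit.

\begin{corollary}\label{cor:unique}
Let $Z,Z':\cC_0\to\cD$ be monoidal functors whose restrictions to $\cH$ are monoidally equivalent. Then there is a local system $\chi:|\cC_0|\to B\mathrm{Aut}_\cD(\one)$ and an equivalence of functors $Z'\simeq Z\otimes\chi$.
\end{corollary}
\begin{proof}
Let $\cH$ act on $\cM=\cP(\cD)$ through the common restriction. This module is nondegenerate, and both $Z$ and $Z'$ are linear. By Theorem~\ref{thm:descent}, whose proof applies to each component, $\Fun_\cH(\cC_0,\cM)\simeq\lim_{\cC_0}\Cell$. The functor $\cM\to\Fun_\cH(\cC_0,\cM)$ given by $m\mapsto Z\otimes m$ thus defines a map from the constant diagram $\cM$ to $\Cell$. It is an equivalence at $\one$, hence everywhere by Proposition~\ref{prop:SvN}. Passing to limits, $\chi\mapsto Z\otimes\chi$ is an equivalence $\Fun(|\cC_0|,\cM)\simeq\Fun_\cH(\cC_0,\cM)$. So $Z'\simeq Z\otimes\chi$ for some $\chi$, and $\chi(\one)\simeq Z'(\one)\simeq\one$.
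\end{proof}

\subsection{Little discs}\label{subsec:discs}

Let $\theta$ be framings, and let $R$ be an $\EE_d$-algebra in a presentably symmetric monoidal category $\cV$. Then $\LMod_R(\cV)$ is $\EE_{2n}$-monoidal under $\otimes_R$.

For $X\in\cH$, a collar of the incoming face makes the interior of $X$ a module over $\RR^d$ in the category of framed manifolds and embeddings. An embedding of a boundary connected sum restricts to an embedding of the disjoint union, compatibly with these module structures. So factorization homology gives a lax $\EE_{2n}$-monoidal functor
\[
\textstyle\int_{(-)}R:\cH\to\LMod_R(\cV).
\]
It is strongly monoidal, because $\int_{X\otimes Y}R\simeq\int_XR\otimes_R\int_YR$ by excision \cite{AF}. It sends $V$ to $H_R:=\int_{S^n\times\RR^{n+1}}R$, and $\omega$ to a pairing $\omega_R:H_R\otimes_RH_R\to R$. Theorem~\ref{thm:A} now gives, for every $n\geq1$:

\begin{corollary}
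The functor $\int_{(-)}R$ extends to an $\EE_{2n}$-monoidal functor $\tC\to\LMod_R(\cV)$ if and only if $\omega_R$ is perfect. In that case the space of extensions is contractible. \qed
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The universal $\EE_d$-algebra is the representable presheaf $R=\RR^d$ on the category of finite disjoint unions of framed $d$-discs. For it, $\int_XR$ is the presheaf $\Emb^\fr(-,X)$.

The space of module maps $\int_XR\to\int_YR$ is the limit of the embedding calculus tower for framed embeddings $X\to Y$ relative to the incoming face. Without framings this identification is in \cite{BW,KK}. Adding framings changes the embedding space and the tower by the same base change \cite[Thm.~A]{KK}. By the theorem of Goodwillie, Klein and Weiss \cite{GW,GK}, the tower converges to the embedding space if $X$ is built, relative to that face, from handles of index at most $d-3$. Our handles have index $n$, and $n\leq d-3$ when $d\geq5$.

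Hence $\int_{(-)}R$ is fully faithful, and by Lemma~\ref{lem:standard} it is an $\EE_{2n}$-monoidal equivalence $\cH\simeq\cH_{\mathrm{alg}}$. The first assertion now follows from Theorem~\ref{thm:A}. For the second, $\End_{\tC}(\one)$ is by definition the fibre of $\End_\cC(\one)\to\Omega|\cC|$. By Remark~\ref{rem:GRW}, $\Omega|\cC|\simeq\Omega^\infty MT\theta$, and $MT\theta=\mathbb S^{-d}$ for framings.
\end{proof}

\end{document}
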